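\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Main Theorem}
\newtheorem*{definition*}{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Rc}{\operatorname{Rc}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\gt}{\tilde g}
\newcommand{\gb}{\bar g}
\newcommand{\Hh}{\hat H}
\newcommand{\Gh}{\hat\Gamma}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Backward uniqueness at a Type I singular time]{Backward uniqueness for the four-dimensional Ricci flow at a Type I singular time}
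\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a Type I solution to the Ricci flow on a closed four-manifold is determined, up to covering, by its limit at the singular time on any open subset of the regular set. Nothing is assumed about the singularity models. The proof continues the solution around the singular time into a complex sector of opening greater than $\pi$ and applies the Phragm\'en--Lindel\"of principle. It follows that the K\"ahler--Ricci flow on a surface is backward unique through all of its contractions.
\end{abstract}
\maketitle

\section{Introduction}

The Ricci flow $\partial_t g=-2\Rc(g)$ tends to simplify a metric, but it discards no information while it remains smooth. Kotschwar \cite{Ko1} proved that two complete solutions of bounded curvature which agree at one time agree at all earlier times, and later found a short proof \cite{Ko2} by logarithmic convexity. In particular, a solution cannot gain a symmetry at a regular time. These results leave open what happens at a singular time, where part of the manifold disappears and a loss of information is most plausible.

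There are two obstacles. Under the Type I bound $|\Rm|\le K/(T-t)$, the frequency used in \cite{Ko2} may grow like a power of $(T-t)^{-1}$. The method then needs the two solutions to approach each other everywhere like $\exp(-(T-t)^{-\beta})$, with $\beta$ large in terms of $K$. Agreement at time $T$ gives only $\beta=1$, and only at regular points. Moreover, one cannot hope to close this gap by working in a bounded regular region, since the heat equation there can be driven to zero by its boundary values \cite{LR}.

The closest results in the literature overcome these obstacles by prescribing the geometry. Kotschwar and Wang \cite{KW1, KW2}, building on \cite{ESS}, treat self-similar solutions with a conical or cylindrical end. For the mean curvature flow, Daniels-Holgate and Hershkovits \cite{DH} treat closed hypersurfaces with isolated asymptotically conical singularities whose entire final slices agree. A conditional result at nondegenerate neckpinches appears in \cite{DHS}.

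Our aim is to remove all assumptions on the singularity models in dimension four, where these models have not been classified. We also need only local information at the final time. Call a point \emph{regular} if the curvature stays bounded near it as $t\nearrow T$. On the set of regular points the solution converges smoothly to a \emph{final metric}.

\begin{theorem*}
Let $g(t)$ and $\gt(t)$, $t\in[0,T)$, be solutions to the Ricci flow on closed connected four-manifolds, each satisfying $|\Rm|\le K/(T-t)$ for some $K$. Suppose that $\varphi$ is an isometry of the final metrics between nonempty open sets of regular points. Then $\varphi^*\gt(t)=g(t)$ for all $t\in[0,T)$, and there is a diffeomorphism between the universal covers which is an isometry for every $t\in[0,T)$.
\end{theorem*}

The passage to covers is necessary, as one sees by comparing a solution with a finite cover of itself.

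In Section \ref{sec:general} we prove a version of this theorem in every dimension, for solutions whose blow-up limits away from finitely many points have parallel Ricci tensor. The key is that, at a regular point, such a solution extends holomorphically in time to $|\arg(T-t)|<\theta$ for any $\theta<\pi$. Once $\theta>\pi/2$, the decay rate $\beta=1$ at that point is enough, and the two solutions never have to be compared near their singularities. In Section \ref{sec:four} we prove a structure theorem which shows that every four-dimensional Type I solution belongs to this class. Section \ref{sec:apps} contains applications to symmetries and to the K\"ahler--Ricci flow.

Several of the tools have a history. Continuation in complex time around a blow-up goes back to Masuda \cite{Ma}, for a semilinear heat equation. The Phragm\'en--Lindel\"of principle was applied to backward uniqueness for linear semigroups in \cite{LRT}. Our choice of gauge is a nonlinear form of complex scaling \cite{AC}. In Section \ref{sec:four} we adapt Brendle's improvement of symmetry \cite{Br, BN} (see \cite{Zhu} for bubble sheets in the mean curvature flow) and the Hamilton--Ivey estimate \cite{H}. Related results on the ends of four-dimensional shrinkers and on nearly cylindrical flows are in \cite{MW} and \cite{BL}; we do not use them.

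\section{A general backward uniqueness theorem for Type I solutions}\label{sec:general}

\subsection{Definitions and conventions}

Let $M=M^n$ be closed and connected. From now on we parametrize solutions by $\tau=T-t$, so that
\begin{equation}\label{eq:brf}
\partial_\tau g=2\Rc(g),\qquad |\Rm|\le K/\tau\qquad\text{on } M\times(0,T],
\end{equation}
and $g(0)$ is the final metric. The word ``forward'' always refers to $t$. We write $g_E$ for the Euclidean metric and $\BB_R$ for the Euclidean ball of radius $R$ about the origin.

A \emph{limit flow} is a pointed limit of $(M,\tau_i^{-1}g(\tau_i\tau),x_i)$, where $\tau_i\to0$ and $x_i\in M$. By the theorems of Hamilton and Perelman \cite{H,P}, every such sequence subconverges. Limit flows are complete, satisfy \eqref{eq:brf} for $\tau\in(0,\infty)$, and are $\kappa$-noncollapsed at all scales for a fixed $\kappa$. Pointed limits of rescaled limit flows are again limit flows.

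If $x_i=p$ for all $i$, the limit $(\Sigma,g_\Sigma(\tau),p_\infty)$ is a \emph{tangent flow} at $p$. By \cite{Na} (see \cite[Section 2]{EMT}), it is a shrinking soliton. That is, for $h=g_\Sigma(1)$ there is a function $f$, whose gradient generates a flow $\phi_u$, such that
\begin{equation}\label{eq:soliton}
\Rc+\nabla^2f=\tfrac12h,\qquad R+|\nabla f|^2=f,\qquad e^{u}g_\Sigma(e^{-u})=\phi_u^*h .
\end{equation}
Moreover, with $d=d_h(p_\infty,\cdot)$ and $C=C(n,K)$,
\begin{equation}\label{eq:fgrowth}
C^{-1}d^2-C\le f\le C(1+d^2).
\end{equation}

\begin{definition*}
A solution to \eqref{eq:brf} is \emph{tame} if there is a finite set $P\subset M$ such that every limit flow for which $\tau_i^{-1/2}d_{g(\tau_i)}(x_i,P)\to\infty$ has parallel Ricci tensor.
\end{definition*}

A \emph{complex metric} is a nondegenerate symmetric complex bilinear form on $TM\otimes\mathbb C$. Its connection and Ricci tensor are defined by the usual formulas. Put $\Bc(H)=H-2\Rc(H)$. Given $\tau_i\to0$, the metrics
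\[
h_i(u)=\tau_i^{-1}e^{u}g(\tau_ie^{-u})
\]
solve the normalized flow $\partial_uh=\Bc(h)$. We abbreviate $h_i=h_i(0)$, $\Rc_i=\Rc(h_i)$ and $B_i=\Bc(h_i)$.

By \cite[Theorem 2]{Ko3}, a complete solution with $|\Rm|\le K_0$ for $t\in[0,1]$ satisfies
\[
t^{j/2+l}|\nabla^j\partial_t^l\Rm|\le C^{j+l+1}(j+l)!,\qquad C=C(n,K_0).
\]
Thus our solutions are analytic in time for $0<\tau<T$. Also, there is $u_0=u_0(n,K)>0$ such that $h_i(u)$ extends holomorphically to $|u|<2u_0$, with $|h_i(u)-h_i|\le1/2$ and with each $h_i$-covariant derivative bounded independently of $i$. Convergence to a limit flow persists for these complex $u$.

If a limit flow has parallel Ricci tensor, then its connection and Ricci tensor do not depend on time. Its normalized form is therefore
\begin{equation}\label{eq:parallel}
h(u)=2\Rc+e^uB,\qquad B=\Bc(h(0)),\qquad 0\le B\le h(0).
\end{equation}
The inequalities hold because $h(u)>0$ for all real $u$. This formula solves the normalized flow for every complex $u$ at which it is nondegenerate.

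\subsection{Complex parabolic systems}

Given $\lambda\in\mathbb C$, a torsion-free complex connection $\Gh(r)$ and a complex vector field $V(r)$, define
\[
\Pc(H)=\partial_rH-\lambda\left(\Bc(H)+\Lc_{W(H)-V}H\right),\qquad W(H)^k=H^{pq}(\Gamma(H)-\Gh)^k_{pq}.
\]
As in DeTurck's trick, the principal part of $\Pc$ is $\partial_r-\lambda H^{pq}\nabla_p\nabla_q$. If $A$ is a complex symmetric matrix with $\Re A>0$, then $\Re A^{-1}>0$. So $\Pc$ is strongly parabolic when $\Re(\lambda^{-1}H)>0$. We fix $\alpha\in(0,1)$ and write $\|\cdot\|_{j+\alpha}$ for H\"older norms, taken uniformly over unit balls, and parabolic when time is present.

\begin{lemma}\label{lem:stab}
Let $(M,h)$ be closed, with injectivity radius at least $C_0^{-1}$, and let $r_0\le1$. Suppose that $\Rm(h)$, $\Hh$, $V$ and $\Gh-\Gamma(h)$ are smooth on $M\times[0,r_0]$ and bounded by $C_0$, together with their derivatives of order at most $10$. Suppose also that $C_0^{-1}\le|\lambda|\le C_0$ and $\Re(\lambda^{-1}\Hh)\ge C_0^{-1}h$. There are $\epsilon$ and $C$, depending only on $n$ and $C_0$, such that if $H_0$ is smooth and
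\[
\eta=\|H_0-\Hh(0)\|_{2+\alpha}+\|\Pc(\Hh)\|_{\alpha}\le\epsilon,
\]
then $\Pc(H)=0$ has a smooth solution with $H(0)=H_0$ and $\|H-\Hh\|_{2+\alpha}\le C\eta$. It is real if the data are real, and holomorphic in $\lambda$ if the data are.
\end{lemma}

\begin{proof}
Let $L$ be the linearization of $\Pc$ at $\Hh$. The local Schauder estimates for parabolic systems \cite{Ei} give
\[
\|v\|_{2+\alpha}\le C(\|Lv\|_\alpha+\|v(0)\|_{2+\alpha}+\sup|v|).
\]
On a time interval of length $r_1$ we have $\sup|v|\le\sup|v(0)|+r_1\|v\|_{2+\alpha}$. So the last term can be dropped by iterating over short intervals. The initial value problem for $L$ thus has a solution operator bounded in terms of $n$ and $C_0$. The equation for $v=H-\Hh$ is $Lv=-\Pc(\Hh)+Q(v)$, with $Q$ analytic and of second order in $v$, and the contraction principle solves it. The iterates are real, or holomorphic in $\lambda$, when the data are. Smoothness follows from parabolic regularity.
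\end{proof}

The next lemma is an instance of the parameter trick of \cite{An, EPS}.

\begin{lemma}\label{lem:analytic}
Let $a(r)$ satisfy $|a|+|a'|\le C_0$ and $\Re a\ge C_0^{-1}$. There are $\epsilon,\sigma,C>0$, depending only on $n$ and $C_0$, with the following property. Suppose that $H$ solves
\[
\partial_rH=a(r)\left(-2\Rc(H)+\Lc_{W(H)}H\right)\quad\text{on }\BB_2\times[0,1],
\]
with $\Gh=0$, and that $\|H-g_E\|_{2+\alpha}\le\eta\le\epsilon$.
\begin{enumerate}
\item[(a)] For $r\in[1/2,1]$, $H(\cdot,r)$ extends holomorphically to the complex ball of radius $\sigma$, continuously in $r$, with $|H-g_E|\le C\eta$.
\item[(b)] The same holds for all $r\in[0,1]$ if $H(\cdot,0)$ extends holomorphically to the complex ball of radius $2$ with $|H(\cdot,0)-g_E|\le\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\omega\in C_c^\infty(\BB_1)$ with $\omega(0)=1$. For small $\xi\in\RR^n$, let $H_\xi(x,r)$ be $H(x+r\xi\omega(x),r)$ in case (a), and $H(x+\xi\omega(x),r)$ in case (b). By the chain rule, $H_\xi$ solves a system whose coefficients are rational in $\xi$ and which agrees with the original system outside $\BB_1$. The difference $H_\xi-H$ vanishes near the lateral boundary. Its initial value is holomorphic in $\xi$ and is $O(\eta)$ in $C^{2+\alpha}$.

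For small complex $\xi$ this system is a small perturbation of $\partial_r-a(r)\Delta$. Hence the Dirichlet problem for $H_\xi-H$ has a unique small solution, obtained by contraction. This solution is $O(\eta)$ and holomorphic in $\xi$. Evaluating it at $x=0$ gives the extension.
\end{proof}

\begin{lemma}\label{lem:regular}
Near a regular point $x_0$ there is a chart in which $g(\cdot,\tau)$ extends holomorphically to a fixed complex ball, continuously in $\tau\in[0,\tau_0]$, for some $\tau_0>0$. If $\gt$ is a second solution, smooth up to $\tau=0$ near $x_0$, and $\gt(0)=g(0)$ there, then
\[
|g(x_0,\tau)-\gt(x_0,\tau)|\le Ce^{-c/\tau}.
\]
\end{lemma}

\begin{proof}
After a parabolic rescaling, $g$ is as close as we like to $g_E$ in $C^{10}$ on $\BB_8\times[0,2]$, in some chart. Solve the heat equation forward from $\tau=2$, with the coordinate functions as initial and boundary values. On $\BB_4\times[0,1]$ the solutions form time-dependent coordinates close to the original ones. In them, $g$ becomes a solution $H$ as in Lemma \ref{lem:analytic}, with $a=1$ and $r=1-\tau$.

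By part (a) of that lemma, $H$ and $W(H)$ extend holomorphically for $\tau\le1/2$. The flow of $-W(H)$, normalized at $\tau=0$, is holomorphic on a smaller ball. It pulls $H$ back to the expression of $g$ in a fixed chart. This proves the first assertion.

The charts obtained for $g$ and $\gt$ are related by an isometry of analytic metrics, which is analytic. So both solutions extend in a single chart, and they satisfy the Ricci flow equation on a complex ball. Let $\|\cdot\|_s$ be the supremum over the complex ball of radius $s$. For $w=g-\gt$ and small $s'<s$, the Cauchy estimates give
\[
\|w(\tau)\|_{s'}\le \frac{C}{(s-s')^2}\int_0^\tau\|w\|_s .
\]
Iterating $l$ times with equal decrements of the radius, we obtain
\[
|w(x_0,\tau)|\le C(Cl^2\tau)^l/l!\le C(C'l\tau)^l.
\]
Now take $l=\lfloor(eC'\tau)^{-1}\rfloor$.
\end{proof}

\subsection{Continuation around the singular time}

\begin{proposition}\label{prop:sector}
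Suppose that $g$ is tame, $x_0$ is regular and $\theta\in(\pi/2,\pi)$. Then $s\mapsto g(x_0,e^{-s})$ extends to a bounded holomorphic function on a half-strip $\{\Re s>s_0,\ |\Im s|<\theta\}$.
\end{proposition}

We will solve the normalized flow along rays $u=\lambda r$. Far from $P$, the solution should follow \eqref{eq:parallel}. Near $P$ it should be stationary, once we add a drift along $\nabla f$ which is cut off at a large radius. This drift is complex, and it amplifies errors by a factor depending on the radius. We therefore proceed in a fixed number of short steps, each with a cutoff radius much smaller than that of the step before.

\begin{proof}
\emph{Step 1: Reductions.} Let $D=\{b<\Re\lambda<2b,\ |\Im\lambda|<\theta\}$. If $b>0$ is small, then $|r\Im\lambda-\arg\lambda|<\pi/2$ for all $\lambda\in\bar D$ and $r\in[0,1]$. Thus, for some $c>0$,
\begin{equation}\label{eq:angle}
\Re(\lambda^{-1}e^{\lambda r})\ge c\qquad(\lambda\in\bar D,\ 0\le r\le1).
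\end{equation}
We will show that any sequence $\tau_i\to0$ has a subsequence along which the functions $\lambda\mapsto g(x_0,\tau_ie^{-\lambda})$ extend holomorphically to $D$ and converge uniformly to $g(x_0,0)$. It then follows that $\lambda\mapsto g(x_0,\tau e^{-\lambda})$ has a uniformly bounded extension to $D$ for all small $\tau$. The real translates of $D$ cover a half-strip, and the extensions agree on overlaps because they agree on the real axis. So this suffices.

Pass to a subsequence along which the rescaled flows converge at each $p\in P$, and the $h_i$-distances between points of $P$ converge in $[0,\infty]$. Discard the points whose tangent flow is flat. Of any points that remain at bounded distance from one another, keep only one. The defining property of $P$ still holds along this subsequence. Moreover $d_{h_i}(x_0,P)\to\infty$, since the limit at $x_0$ is flat.

Near $x_0$ we use the chart of Lemma \ref{lem:regular}, normalized so that $g(x_0,0)=g_E$ and dilated by $\tau_i^{-1/2}$. In these coordinates, $h_i\to g_E$ on every complex ball. The balls $\BB_R$ below refer to them, and all limits are uniform in $\lambda\in D$.

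\emph{Step 2: The inductive statement.} Choose an integer $N$ with $|\lambda|<Nu_0$ on $\bar D$, and put $r_j=j/N$. A \emph{$j$-chain} is a family $H^\lambda(r)$ of complex metrics on $M$, for $\lambda\in D$ and $r\in[0,r_j]$, with the following properties. It starts at $h_i$, is holomorphic in $\lambda$ and is continuous in $r$. On each interval $[r_l,r_{l+1}]$ it is a smooth solution of $\Pc(H)=0$, for some $\Gh$ and $V$ which vanish on $\BB_2$. Finally, $H$, $\Gh$ and $V$ are real when $\lambda$ is real.

We claim that, for each $j\le N$ and all large $i$, there are $j$-chains $H_i$ and smooth functions $\rho_i:M\to[0,r_j]$ such that, as $i\to\infty$:
\begin{enumerate}
\item[(i)] $\|H_i(r_j)-(2\Rc_i+e^{\lambda\rho_i}B_i)\|_{2+\alpha}\to0$ on $(M,h_i)$;
\item[(ii)] $d\rho_i$ and each of its covariant derivatives tend to zero uniformly;
\item[(iii)] $\rho_i=0$ near $P$ and $\rho_i=r_j$ near $x_0$, on balls whose $h_i$-radii tend to infinity;
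\item[(iv)] $\|e^{-\lambda r}H_i-g_E\|_{2+\alpha}\to0$ on $\BB_2\times[0,r_j]$.
\end{enumerate}
For $j=0$ we take $\rho_i=0$.

\emph{Step 3: The inductive step.} Assume the claim for some $j<N$, and fix a large number $L$. Let $\zeta:\RR\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. On the tangent flow at each $p\in P$, define
\[
X=\nabla f,\qquad \chi=\zeta\left(L^{-1}\log(1+f)\right).
\]
By \eqref{eq:fgrowth}, $\chi$ has compact support. By \eqref{eq:soliton} and Shi's estimates, $|X|^2\le f$ and all derivatives of $X$ are bounded. Hence $d\chi$ and $X\otimes d\chi$ are $O(1/L)$ in every $C^l$.

Transplant $\chi$ and $X$ to $M$ by the embeddings that realize the convergence, and extend $\chi$ by zero. For large $i$, the supports belonging to different $p$ are disjoint, lie in $\{\rho_i=0\}$, and are far from $x_0$. For $r\in[r_j,r_{j+1}]$, put $u=\lambda(r-r_j)$ and
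\begin{align*}
\Hh&=(I-uX\otimes d\chi)^*\left[h_i\big(u(1-\chi)\big)\right]+(e^{\lambda\rho_i}-1)e^uB_i,\\
V&=\frac{\chi X}{1-u\,d\chi(X)},\qquad \rho'=\rho_i+(1-\chi)(r-r_j).
\end{align*}
The bracket denotes the tensor whose value at $x$ is $h_i(u(1-\chi(x)))$ evaluated at $x$. Note that $\Hh(r_j)=2\Rc_i+e^{\lambda\rho_i}B_i$.

At each point, either $\chi=0$ or $\rho_i=0$. Therefore
\[
\Hh-(2\Rc_i+e^{\lambda\rho'}B_i)=(I-uX\otimes d\chi)^*\left[h_i\big(u(1-\chi)\big)\right]-\big(2\Rc_i+e^{u(1-\chi)}B_i\big).
\]
The right side vanishes on the open set where $\chi=1$ identically. By \eqref{eq:fgrowth}, all other points are at a distance from $P$ which tends to infinity with $L$. Tameness and \eqref{eq:parallel} now give
\begin{equation}\label{eq:model}
\lim_{L\to\infty}\limsup_{i\to\infty}\ \sup_r\|\Hh-(2\Rc_i+e^{\lambda\rho'}B_i)\|_{C^3(M,h_i)}=0 .
\end{equation}
For the same reason, $0\le B_i\le h_i$ holds up to an arbitrarily small error wherever $\rho'\ne0$. Since $2\Rc_i=h_i-B_i$, it follows from \eqref{eq:angle} that $\Re(\lambda^{-1}\Hh)\ge(c/2)h_i$ for large $L$ and $i$.

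Let $\Gh$ be the Levi-Civita connection of $\Hh$, cut off within $\BB_3$ so that it vanishes on $\BB_2$. We claim that, for fixed $L$,
\begin{equation}\label{eq:residual}
\|\Pc(\Hh)\|_\alpha\to0\qquad\text{as } i\to\infty.
\end{equation}
It suffices to check that the expression vanishes in the limit along any sequence of base points $x_i$.

Suppose first that $d_{h_i}(x_i,P)\to\infty$. Then $\chi=0$ near $x_i$, and $\rho_i$ subconverges to a constant $z$. So $\Hh$ subconverges to $2\Rc+e^{\lambda z+u}B$, a solution of the form \eqref{eq:parallel}. Also $W(\Hh)\to0$, including on $\BB_3$, where $\Hh\to e^{\lambda r}g_E$.

Suppose next that $d_{h_i}(x_i,P)$ is bounded. By (iii), $\Hh$ converges on a tangent flow to
\[
E(u)=(I-uX\otimes d\chi)^*\left[h\big(u(1-\chi)\big)\right],
\]
where $h(u)=\phi_u^*h$ for real $u$. For such $u$ we have $E=\Psi_u^*h$, where $\Psi_u(x)=\phi_{u(1-\chi(x))}(x)$. Set $X_u=\Psi_u^*X=X/(1-u\,d\chi(X))$. Then $\partial_uE=\Lc_{(1-\chi)X_u}E$, while \eqref{eq:soliton} gives $\Bc(E)=\Lc_{X_u}E$. Hence
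\[
\partial_uE=\Bc(E)-\Lc_VE .
\]
Both sides are holomorphic in $u$, so the identity holds for complex $u$ as well. This proves \eqref{eq:residual}.

Now apply Lemma \ref{lem:stab} with initial value $H_i(r_j)$. Its constants depend on $L$, through $V$, but not on $i$. By (i) and \eqref{eq:residual}, the chain extends to $[r_j,r_{j+1}]$, with $\|H_i-\Hh\|_{2+\alpha}\to0$. Finally, let $L=L_i$ tend to infinity sufficiently slowly, and take $\rho'(r_{j+1})$ as the new $\rho_i$. Then (i) follows from \eqref{eq:model}, and (ii)--(iv) follow from the construction.

\emph{Step 4: Removing the gauge.} Take $j=N$. On $\BB_2\times[0,1]$, the tensor $e^{-\lambda r}H_i$ satisfies the equation of Lemma \ref{lem:analytic} with $a=\lambda e^{-\lambda r}$. By \eqref{eq:angle}, $\Re a$ has a positive lower bound. By (iv) and part (b) of that lemma, $H_i$ extends to a fixed complex ball, on which $e^{-\lambda r}H_i\to g_E$ and $W(H_i)\to0$. The extension is bounded, and is holomorphic in $\lambda$ at real points, so it is jointly holomorphic.

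For large $i$ we may therefore solve $\partial_rY=-\lambda W(H_i)(Y,r)$, with $Y(y,0)=y$, for $y$ near $0$ and $r\in[0,1]$. The function
\[
F_i(\lambda)=e^{-\lambda}\big(Y(\cdot,1)^*H_i(1)\big)(0)
\]
is holomorphic on $D$ and converges uniformly to $g_E$.

When $\lambda$ is real, $Y$ is the restriction of the flow of the real vector field $-\lambda(W(H_i)-V)$ on $M$. This flow pulls $H_i$ back to a solution of $\partial_rH=\lambda\Bc(H)$ which starts at $h_i$. By forward uniqueness, that solution is $h_i(\lambda r)$. Thus, for real $\lambda$, $F_i(\lambda)$ is the matrix of $g(x_0,\tau_ie^{-\lambda})$ in the undilated chart. This is the extension required in Step 1.
\end{proof}

\subsection{A general backward uniqueness theorem}

\begin{theorem}\label{thm:general}
Let $g$ and $\gt$ be tame solutions to \eqref{eq:brf} on closed connected $n$-manifolds. Let $\varphi$ be an isometry of $g(0)$ and $\gt(0)$ between nonempty open sets of regular points. Then $\varphi^*\gt(\tau)=g(\tau)$ for all $\tau\in[0,T]$. Moreover, near any point, $\varphi$ is induced by a diffeomorphism of the universal covers which is an isometry for every $\tau\in(0,T]$.
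\end{theorem}

\begin{proof}
Fix $x$ in the domain of $\varphi$, and let $w(s)$ be a component of $(g-\varphi^*\gt)(x,e^{-s})$. By Proposition \ref{prop:sector} with $\theta=3\pi/4$, $w$ is a bounded holomorphic function of $z=e^{2s/3}$ on a half-plane $\Re z\ge z_0$. By Lemma \ref{lem:regular}, $|w|\le C\exp(-cz^{3/2})$ for real $z$.

For any $A>0$, the function $we^{A(z-z_0)}$ has exponential type, and is bounded on the real ray and on the line $\Re z=z_0$. By the Phragm\'en--Lindel\"of principle it is bounded in each of the two quadrants. It is therefore bounded in the half-plane by its supremum on the boundary line, which does not depend on $A$. Letting $A\to\infty$ gives $w=0$. Analyticity in time then shows that $\varphi^*\gt=g$ at $x$ for all $\tau$.

Now fix $\tau_1\in(0,T)$. The metrics $g(\tau_1)$ and $\gt(\tau_1)$ are real-analytic \cite{Ba}. A local isometry between complete, simply connected, analytic manifolds extends to a global one, so a local lift of $\varphi$ extends to an isometry $\Phi$ of the universal covers at time $\tau_1$. The lifted solutions $g$ and $\Phi^*\gt$ are complete, have bounded curvature on compact time intervals, and agree at $\tau_1$. By forward and backward uniqueness \cite{CZ,Ko1}, they agree for all $\tau\in(0,T]$.
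\end{proof}

\section{Type I solutions in dimension four}\label{sec:four}

In this section $n=4$. By a \emph{cylinder} we mean a solution covered by $S^k\times\RR^{4-k}$, where $k\in\{2,3\}$ and the sphere is round. It need not become singular at $\tau=0$. The Main Theorem follows from Theorem \ref{thm:general} and the next result.

\begin{theorem}\label{thm:tame}
For any solution to \eqref{eq:brf} on a closed four-manifold, there is a finite set $P$ such that every limit flow with $\tau_i^{-1/2}d_{g(\tau_i)}(x_i,P)\to\infty$ is flat or a cylinder. In particular, the solution is tame.
\end{theorem}

The main point is that a solution which is everywhere close to a cylinder, for all earlier times, is a cylinder. We first prove that it is symmetric, and then that its curvature is nonnegative.

\subsection{Improvement of symmetry}

Let $k\in\{2,3\}$ and $m=4-k$, and put
\[
\gb(\tau)=2(k-1)\tau\,g_{S^k}+g_{\RR^m},\qquad \mathcal C_R=S^k\times\BB_R\subset S^k\times\RR^m .
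\]
We write $y$ for the coordinate on $\RR^m$. A solution $(Z,g(\tau))$, $\tau\ge1$, is \emph{$\delta$-cylindrical} if the following holds at every point $(x,\tau_0)$. The scalar curvature is positive. After we translate time and rescale, so that $\tau_0=1$ and $R(x,\tau_0)=R(\gb(1))$, there is a local diffeomorphism $\mathcal C_{1/\delta}\to Z$ which takes a point of $S^k\times\{0\}$ to $x$ and under which $g$ is $\delta$-close to $\gb$ in $C^{[1/\delta]}$ for $\tau\in[1,1/\delta]$. We call such a map a \emph{chart} at $(x,\tau_0)$.

\begin{lemma}\label{lem:symmetry}
If $\delta$ is small, then each time slice of a $\delta$-cylindrical solution is locally a warped product $g_B+\psi^2g_{S^k}$ over an $m$-dimensional base. In a chart, its fibers are $C^1$-close to the standard spheres.
\end{lemma}

\begin{proof}
Let $\mathfrak g=\mathfrak{so}(k+1)$. A \emph{frame} is a linear map $a\mapsto V_a$ from $\mathfrak g$ to vector fields, and $U$ denotes the standard action on $S^k\times\RR^m$. The \emph{$l$-defect} of a frame is
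\[
\|\Lc_Vg\|_{C^l}+\|[V_a,V_b]-V_{[a,b]}\|_{C^0},
\]
maximized over unit elements of $\mathfrak g$. Let $d$ be the Lie algebra differential for the action of $\mathfrak g$ by $\Lc_U$. By Whitehead's lemmas, every $1$- or $2$-cocycle with values in a finite-dimensional module is a coboundary.

For a vector field $W$, the tensor $\nabla^2W$ is a linear combination of $\nabla\Lc_Wg$ and $\Rm*W$. So for $l\ge1$, $g$ close to $\gb(1)$, and products $O'\subset O$ of $S^k$ with fixed bounded convex open sets,
\begin{equation}\label{eq:korn}
\|W\|_{C^{l+1}(O)}\le C\left(\|\Lc_Wg\|_{C^l(O)}+\|W\|_{L^2(O')}\right).
\end{equation}

\emph{Step 1: Frames of small defect are nearly unique.} Fix $R>0$ and $l\in\{2,4\}$. There are $c$ and $C$ such that, if $g$ is $c$-close to $\gb(1)$ in $C^{10}(\mathcal C_R)$, and $V$, $V'$ are $c$-close to $U$ in $C^1$ and have $l$-defect at most $\mu$, then
\begin{equation}\label{eq:unique}
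\|V-V'\circ\Ad\gamma\|_{C^{l+1}}\le C\mu\qquad\text{for some }\gamma\in SO(k+1).
\end{equation}
To see this, choose $\gamma$ to minimize the $L^2$-distance $s$, and replace $V'$ by $V'\circ\Ad\gamma$. By \eqref{eq:korn} it suffices to show that $s\le C\mu$. If this fails along a sequence with $c\to0$, then $(V-V')/s$ subconverges in $C^2$ to a nonzero frame $J$ of Killing fields of $\gb(1)$, with $dJ=0$. Thus $J_a=[U_a,J_0]$ for a Killing field $J_0$. The Euclidean part of $J_0$ commutes with $U$, so $J$ is tangent to the orbit $\{U\circ\Ad\gamma\}$. But minimality makes $J$ orthogonal to this orbit, a contradiction.

\emph{Step 2: The contradiction sequence.} Let $\mu(x,\tau)$ be the infimum of the $4$-defect on $\mathcal C_1$ at time $1$, over all charts at $(x,\tau)$ and all frames $c$-close to $U$. Taking $V=U$ shows that $\mu\le C\delta$. By \eqref{eq:unique}, we need only consider frames that are $C\delta$-close to $U$ in $C^5$. We claim that $\mu\equiv0$ when $\delta$ is small.

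If not, there are $\delta_j$-cylindrical solutions, with $\delta_j\to0$, for which $\mu_j=\sup\mu>0$. Pull them back by charts at points where $\mu>\mu_j/2$. The resulting solutions $g_j$ converge to $\gb$. Charts at nearby points lift to the model, where they subconverge to homotheties. So we have the following, uniformly for $(y,\tau)$ in compact sets.
\begin{enumerate}
\item[$(*)$] For large $j$, there is a frame on $S^k\times B(y,\sqrt\tau/2)$, converging to $U$, whose $4$-defect relative to $\tau^{-1}g_j(\tau)$ is at most $C\mu_j$.
\end{enumerate}
Here and below, $C$ does not depend on $y$, $\tau$, $j$, or the large number $A$ which we now fix.

\emph{Step 3: A frame on a large region.} We first glue the frames $(*)$ at time $A$, measuring lengths with $A^{-1}g_j(A)$. Suppose that a frame $V$ has been constructed on $\mathcal C_R$, with defect at most $\mu'$ on unit balls, where $\mu'\ge\mu_j$. Take the frames $(*)$ centered at a fine net on $\partial\BB_R$. By \eqref{eq:unique} and \eqref{eq:korn}, after composition with suitable maps $\Ad\gamma$, they are $C\mu'$-close in $C^5$ to $V$ and to their neighbors. A partition of unity now gives a frame on $\mathcal C_{R+1/16}$, equal to $V$ on $\mathcal C_{R-1/2}$, with defect at most $C\mu'$.

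Iterating, and returning to the original scale, we obtain a time-independent frame $V$ on $\mathcal C_{R_j}$, where $R_j\to\infty$ slowly. It converges to $U$, and its scale-invariant $4$-defect at time $A$, near $y$, is at most $C\mu_je^{C|y|/\sqrt A}$.

Let $\beta(\tau)$ be the $2$-defect of $V$ on $S^k\times B(y,1/4)$ at time $\tau\in[1,A]$. By \eqref{eq:unique}, $V$ is $C_A(\beta+\mu_j)$-close in $C^3$ to a frame $V'$ as in $(*)$. Also $\|\Lc_{V'}\Rc\|_{C^2}\le C_A\mu_j$, since $\Lc_{V'}\Rc$ is the linearized Ricci operator applied to $\Lc_{V'}g_j$. Therefore
\[
\|\partial_\tau\Lc_Vg_j\|_{C^2}=2\|\Lc_V\Rc\|_{C^2}\le C_A(\beta+\mu_j),
\]
and Gronwall's inequality gives $\beta\le C_A\mu_je^{C|y|}$.

Now solve $\partial_t\tilde V=\Delta\tilde V+\Rc(\tilde V)$ on $\mathcal C_{R_j}$, forward from $\tau=A$, with initial and boundary values $V$. Then $\Lc_{\tilde V}g_j$ solves the Lichnerowicz heat equation \cite[Section 5]{Br}. The vector field $\Delta V+\Rc(V)$ is a contraction of $\nabla\Lc_Vg_j$. So the maximum principle and the Schauder estimates show that $\tilde V-V$ is bounded by $C_A\mu_je^{C|y|}$, locally in $C^{2+\alpha}$.

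Hence $\mu_j^{-1}\Lc_{\tilde V}g_j$ subconverges, smoothly for $\tau<A$, to a solution $q$ of the Lichnerowicz heat equation on the model. It grows at most exponentially and is continuous up to $\tau=A$, where
\begin{equation}\label{eq:qinitial}
|q(A)|_{\gb(A)}\le Ce^{C|y|/\sqrt A}.
\end{equation}
At $\tau=1$, the fields $\mu_j^{-1}([\tilde V_a,\tilde V_b]-\tilde V_{[a,b]})$ subconverge smoothly, by \eqref{eq:korn}, to fields $Y(a,b)$. Commuting Lie derivatives and using the Jacobi identity, we find that
\begin{equation}\label{eq:cocycle}
\Lc_Y\gb=dq,\qquad dY=0 .
\end{equation}

\emph{Step 4: The linear estimate.} We claim that there is a frame $W$ such that, at $\tau=1$,
\begin{equation}\label{eq:decay}
q=\Lc_W\gb+e,\qquad \|e\|_{C^4(\mathcal C_2)}\le CA^{-1/4}.
\end{equation}
Averaging \eqref{eq:cocycle} over $SO(k+1)$ shows that the invariant part of $q_{[a,b]}$ is a Lie derivative of $\gb$. Since $\mathfrak g=[\mathfrak g,\mathfrak g]$, this disposes of the invariant part of $q$.

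Expand the remaining part in eigentensors of the Lichnerowicz Laplacian of the unit sphere. Consider a component with $p\in\{0,1,2\}$ spherical indices and eigenvalue $-\nu$. Its coefficient at time $\tau$ is $(\tau/A)^{\nu/(2k-2)}$ times a solution of the heat equation on $\RR^m$. By \eqref{eq:qinitial}, for bounded $y$ and $\tau\in[1,2]$ this component has size at most
\[
CA^{p/2-\nu/(2k-2)},
\]
and each $y$-derivative gains a factor $A^{-1/2}$. The same bound holds in $L^2(S^k)$ for a sum of such components, with $\nu$ replaced by its least value.

If $p\le1$, then $\nu\ge k$, so the exponent is at most $-1/4$. If $p=2$, then $\nu\ge2k$ and the exponent is at most $-1/2$, with one exception. The exceptional components are $\varphi(y)\,\omega\,g_{S^k}$, where $\omega$ is a first spherical harmonic. For these, $\nu=k$ and the exponent is at most $1/4$. So $\varphi$ differs by $O(A^{-3/4})$ from an affine function $\varphi_0$. But
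\[
\Lc_{W_0}\gb(1)=-4(k-1)\varphi_0\,\omega\,g_{S^k}\qquad\text{for}\quad W_0=\varphi_0\nabla^{S^k}\omega-2(k-1)\omega\nabla\varphi_0 .
\]
Together with interior estimates for the other components, this proves \eqref{eq:decay}.

\emph{Step 5: Conclusion.} Put $Y'=Y-dW$. Then $dY'=0$ and $\Lc_{Y'}\gb=de$. Let $Y''$ be the $L^2(\mathcal C_1)$-projection of $Y'$ to the Killing fields. By \eqref{eq:korn} and compactness, $|Y'-Y''|\le CA^{-1/4}$. The projection is equivariant, so $dY''=0$, and hence $Y''=dJ$ for a frame $J$ of Killing fields.

The frame $\tilde V(1)-\mu_j(W+J)$ converges to $U$, and its $4$-defect on $\mathcal C_1$ is at most $(CA^{-1/4}+o(1))\mu_j$. For large $A$ and $j$, this contradicts the choice of the base points.

Thus $\mu\equiv0$. Passing to a limit of frames, we find near each point an action of $\mathfrak g$ by Killing fields which is $C\delta$-close to $U$. On an invariant neighborhood of the central sphere, it integrates to an action of $\operatorname{Spin}(k+1)$ which is $C^1$-close to the standard one. It is therefore conjugate to the standard action by a map close to the identity \cite{GK}. The isotropy group acts irreducibly on the tangent spaces of $S^k$ and trivially on $\RR^m$, so an invariant metric is a warped product.
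\end{proof}

\subsection{A pinching estimate}

\begin{lemma}\label{lem:pinch}
If $\delta=\delta(K)$ is small, then a complete $\delta$-cylindrical solution with $|\Rm|\le K/\tau$ is a cylinder.
\end{lemma}

\begin{proof}
The fibers in Lemma \ref{lem:symmetry} are tangent to the top eigenspace of $\Rc$. So they, and their radius $\psi$, are globally defined. Put $\xi=\nabla\log\psi$ and $\Box=\partial_t-\Delta$. In evolving orthonormal frames, the curvature operator satisfies $\Box\Rm=2Q$, where $Q=\Rm^2+\Rm^\#$.

Let $N$ be the norm of the negative part of $\Rm$. This is a convex function of $\Rm$, so $\Box N\le2\,dN(Q)$ in the barrier sense where $N>0$. We will find a smooth function $S$, comparable to $R$, and a function $\Lambda$, such that
\begin{equation}\label{eq:pair}
\Box N\le2\Lambda N-\tfrac23N^2,\qquad \Box S\ge2\Lambda S .
\end{equation}
Let $\lambda$ now denote the sectional curvature of the planes tangent to the fibers, and let $X=-\psi^{-1}\nabla_B^2\psi$ be the tensor of mixed curvatures.

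If $k=3$, then $X$ is a number $x$. The eigenvalues $\lambda$ and $x$ of $\Rm$ correspond to the eigenvalues $2\lambda^2+x^2$ and $x^2+2\lambda x$ of $Q$. So \eqref{eq:pair} holds with $S=R=6(\lambda+x)$ and $\Lambda=2\lambda$.

If $k=2$, let $x,y$ be the eigenvalues of $X$, and let $w$ be the curvature of the base. All three are $O(\delta\lambda)$. The eigenvalues of $\Rm$ are $\lambda,x,x,y,y,w$, and the corresponding eigenvalues of $Q$ are
\begin{align*}
Q_\lambda&=\lambda^2+|X|^2,& Q_x&=x^2+\lambda x+yw,\\
Q_w&=w^2+2xy,& Q_y&=y^2+\lambda y+xw .
\end{align*}
Let $a,b,c\ge0$ be the negative parts of $x,y,w$, so that $N^2=2a^2+2b^2+c^2$. Then
\begin{align*}
N\,dN(Q)&=-2aQ_x-2bQ_y-cQ_w\\
&\le\lambda(N^2-c^2)-(2a^3+2b^3+c^3)+4ab\,w_++4c(ay_++bx_+).
\end{align*}
We estimate the last three terms by $2a^3+2b^3+c^3\ge N^3/\sqrt5$ and
\begin{align*}
4ab\,w_+&\le N^2(w+c)\le wN^2+\frac{\lambda c^2}{2}+\frac{N^4}{2\lambda},\\
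4c(ay_++bx_+)&\le2\sqrt2\,cN|X|\le\frac{\lambda c^2}{2}+\frac{4|X|^2}{\lambda}N^2 .
\end{align*}
Since $N=O(\delta\lambda)$, the first inequality in \eqref{eq:pair} follows, with $\Lambda=\lambda+w+4|X|^2/\lambda$.

For the second, take $S=\lambda+5\tr X-w$. The splitting of the tangent bundle is parallel in horizontal directions. In a unit vertical direction $v$, it rotates with generator $\pm v\wedge\xi$. Taking account of these rotations in $\Delta\Rm$ gives
\begin{align*}
\Box\lambda&=2Q_\lambda+4X(\xi,\xi)-4\lambda|\xi|^2,\\
\Box\tr X&=2(Q_x+Q_y)+2(\lambda+w-\tr X)|\xi|^2,\\
\Box w&=2Q_w+4X(\xi^\perp,\xi^\perp)-4w|\xi|^2,
\end{align*}
where $\xi^\perp$ is $\xi$ rotated through a right angle in the base. A rotation of the splitting in time would not affect these traces. The terms containing $\xi$ contribute $(6+O(\delta))\lambda|\xi|^2\ge0$ to $\Box S$. Since $S\le5\lambda/4$, the remaining terms satisfy
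\[
Q_\lambda+5(Q_x+Q_y)-Q_w=(\lambda+w)S+6|X|^2-2xy\ge\Lambda S .
\]
This proves \eqref{eq:pair}.

The bounded function $v=N/S$ therefore satisfies
\[
\Box v\le2\langle\nabla\log S,\nabla v\rangle-\tfrac23Sv^2
\]
where it is positive. Suppose that $v_*=\sup v>0$, and take a chart at a point where $v>v_*-\epsilon$. Subtract from $v$ the function $2\epsilon(|z|^2+\tau-1)$, where $z$ is the Euclidean coordinate of the chart. The maximum of the difference over $\overline{\mathcal C_1}\times[1,2]$ is attained where $|z|<1$ and $\tau<2$. There the inequality gives $(v_*-\epsilon)^2\le C\epsilon$, which is false for small $\epsilon$. Hence $\Rm\ge0$.

Along each complete horizontal geodesic, $\psi$ is now concave and positive. So $\psi$ is constant on each time slice, which finishes the proof if $k=3$. If $k=2$, then $\Box w=2w^2$ and $0\le w\le C\delta K/\tau\le1/(4\tau)$. The maximum principle gives $\sup w(\tau)\le(A/\tau)^{1/2}\sup w(A)$ for $A>\tau$. Letting $A\to\infty$ shows that $w=0$.
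\end{proof}

\subsection{A gap lemma}

Let $\mathcal K$ be the cone consisting of $0$ and the curvature tensors of all cylinders. Define the scale-invariant quantity
\[
\Ec=\tau\operatorname{dist}(\Rm,\mathcal K)+\tau^{3/2}|\nabla\Rm| .
\]
If $\Ec=0$ for $\tau\ge1$ on a limit flow, then that flow is flat or a cylinder, and $\Ec=0$ for all $\tau$ by forward uniqueness.

\begin{lemma}\label{lem:gap}
There is $\epsilon>0$ such that a limit flow with $\Ec\le\epsilon$ for $\tau\ge1$ has $\Ec\equiv0$.
\end{lemma}

\begin{proof}
We use pseudolocality in the form of \cite[Theorem 1.2]{Lu}. There is $\epsilon_0=\epsilon_0(\kappa)$ such that, on a limit flow, the bound $|\Rm|\le\epsilon_0^2/\sigma$ on $B_{g(\sigma)}(x,\sqrt\sigma/\epsilon_0)$ at time $\sigma$ implies
\begin{equation}\label{eq:pseudo}
|\Rm|\le1/\sigma\quad\text{on }B_{g(\tau)}(x,\sqrt\sigma)\quad\text{for all }\tau\le\sigma .
\end{equation}
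Put $\eta=\epsilon_0^2/4$. If $\Ec$ is small at time $\sigma$, then the hypothesis follows from $\sigma|\Rm|(x,\sigma)\le2\eta$.

Consider nonflat limit flows $Z_j$ with $\sup_{\tau\ge1}\Ec\to0$, and arbitrary points $(x_j,\tau_j)$ with $\tau_j\ge1$. Let $\sigma_j$ be the least $\sigma\ge\tau_j$ with $\sigma|\Rm|(x_j,\sigma)\ge\eta$. Such a time exists, since otherwise we could let $\sigma\to\infty$ in \eqref{eq:pseudo} and conclude that $Z_j$ is flat. Rescaled so that $\sigma_j=1$, the flows subconverge for $\tau>0$ to a cylinder.

If $\tau_j/\sigma_j\to0$, then $|\Rm|=\eta$ on this cylinder at time $1$. So \eqref{eq:pseudo} applies at every point, and by Shi's estimates the convergence is smooth on compact sets up to $\tau=0$.

Whether or not $\tau_j/\sigma_j\to0$, the flows rescaled by the scalar curvature at $(x_j,\tau_j)$ therefore subconverge to a cylinder. Since the points were arbitrary, $Z_j$ is $\delta$-cylindrical for large $j$; the value of $k$ is constant by connectedness. Now apply Lemma \ref{lem:pinch}.
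\end{proof}

\subsection{Proof of Theorem \ref{thm:tame}}

With $\epsilon$ as in Lemma \ref{lem:gap}, call a point of $M\times(0,T]$ \emph{bad} if $\Ec>\epsilon$ there. There are $A$ and $\tau_1$ such that each bad point $(x,\tau)$ with $\tau\le\tau_1$ has a bad \emph{successor} $(x',\tau')$, satisfying
\[
2\tau\le\tau'\le A\tau,\qquad d_{g(\tau')}(x,x')\le A\sqrt{\tau'} .
\]
Otherwise some limit flow would have $\Ec\ge\epsilon$ at its base point and $\Ec\le\epsilon$ for $\tau\ge2$. After rescaling, this contradicts Lemma \ref{lem:gap}.

Next we claim that there is $R_1$ such that, on every tangent flow, $\Ec(x,1)\le\epsilon/2$ whenever $d(x,p_\infty)\ge R_1$. Consider tangent flows with potentials $f_j$, and points $x_j$ whose distance from the base point tends to infinity. By \eqref{eq:soliton} and \eqref{eq:fgrowth}, $|\nabla f_j|(x_j)\to\infty$, while $\nabla^2f_j$ is bounded. So the functions $(f_j-f_j(x_j))/|\nabla f_j|(x_j)$ subconverge to a function with parallel unit gradient. The limit flow thus splits a line at $\tau=1$. It splits for $\tau\le1$ by forward uniqueness, and for all $\tau$ by analyticity in time.

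The three-dimensional factor is ancient, so it has nonnegative curvature \cite{Ch}. A $\kappa$-noncollapsed ancient solution in dimension three with $|\Rm|\le K/\tau$ and nonnegative curvature is flat, or is covered by the round $S^3$ or $S^2\times\RR$ \cite{Ni,Ha,Z}. Hence $\Ec=0$ on the limit, which proves the claim.

Fix $p\in M$, and put $\varrho(x,\tau)=\tau^{-1/2}d_{g(\tau)}(x,p)$. By the claim and compactness, for each $R_2$ there is $\tau_*\le\tau_1$ such that
\begin{equation}\label{eq:annulus}
\text{no point with }\tau\le\tau_*\text{ and }R_1\le\varrho\le R_2\text{ is bad.}
\end{equation}
We will show that, for $x$ in some neighborhood $O_p$ of $p$ and $\tau$ small, no point with $\varrho\ge R_1$ is bad.

Suppose instead that $(x_i,\tau_i)$ are bad, with $x_i\to p$, $\tau_i\to0$ and $\varrho\ge R_1$. Form a sequence of successors starting from $(x_i,\tau_i)$. By Perelman's distance estimate \cite[Lemma 8.3]{P},
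\[
d_{g(\sigma)}\le d_{g(\tau)}+C\sqrt\sigma\qquad\text{for }\tau\le\sigma.
\]
The times at least double at each step. So, by induction, there is a constant $C_A$ such that every member $(x,\tau)$ of the sequence satisfies $d_{g(\tau)}(x,x_i)\le C_A\sqrt\tau$. Enlarging $C_A$, the curvature bound also gives $\varrho(x,\tau)\le C_A(\varrho(x',\tau')+A)$ for consecutive members.

Take $R_2=C_A(R_1+A)+C_A+1$ in \eqref{eq:annulus}. If a member with $\tau\le\tau_*$ has $\varrho\ge R_1$, then it has $\varrho>R_2$, and so its successor has $\varrho>R_1$. Hence every member with $\tau\le\tau_*$ has $\varrho>R_2$. The last of them has $\tau>\tau_*/A$. Since $x_i\to p$, it satisfies
\[
\varrho\le C_A+\tau^{-1/2}d_{g(\tau)}(x_i,p)\le C_A+1
\]
for large $i$. This is a contradiction.

Finally, choose a finite set $P$ such that the sets $O_p$, $p\in P$, cover $M$. If $\tau_i^{-1/2}d_{g(\tau_i)}(x_i,P)\to\infty$, then the corresponding limit flow has $\Ec\le\epsilon$ everywhere. By Lemma \ref{lem:gap}, it is flat or a cylinder. \qed

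\section{Applications and further remarks}\label{sec:apps}

\subsection{Symmetries}

Taking $\gt=g$ in Theorems \ref{thm:general} and \ref{thm:tame} shows that no symmetry is created at the singular time, even locally.

\begin{corollary}
For a Type I solution on a closed four-manifold, every germ of an isometry of the final metric is induced by a map of the universal cover which is an isometry at all earlier times.
\end{corollary}

\subsection{The K\"ahler--Ricci flow on surfaces}

By a \emph{K\"ahler--Ricci flow with contractions} we mean a finite succession of K\"ahler--Ricci flows on compact connected complex surfaces, starting from a smooth metric at $t=0$, of the following kind. At each transition time, finitely many disjoint $(-1)$-curves are blown down. Away from these curves and their images, the metrics converge smoothly to the same K\"ahler metric from both sides. Such flows were constructed by Song and Weinkove \cite{SW}.

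Conlon, Hallgren and Ma \cite{CHM} proved that a finite-time singularity of the K\"ahler--Ricci flow on a compact surface is of Type I if the volume stays bounded away from zero. The next statement therefore needs no assumption on the curvature.

\begin{corollary}
Suppose that, at some time $T>0$, two K\"ahler--Ricci flows with contractions contain nonempty smooth open subsets which are isometric. Then their initial metrics have isometric universal covers.
\end{corollary}

\begin{proof}
Let $T'$ be the last time before $T$ at which either flow contracts a curve, or $0$ if there is none. Each flow is either smooth at $T$ or, by \cite{CHM}, of Type I there. By the Main Theorem, the given map is an isometry for all $t\in(T',T]$. If $T'>0$, the map is also an isometry at $T'$, once finitely many points are removed from its domain, and we repeat the argument. After finitely many steps we reach an interval beginning at $0$, where the Main Theorem gives the conclusion.
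\end{proof}

\subsection{Other singularities}

Theorem \ref{thm:general} holds in every dimension, but we have verified its hypothesis only in dimension four. The proof of Theorem \ref{thm:tame} uses the fact that three-dimensional noncollapsed ancient solutions of Type I are locally symmetric, and this fails in higher dimensions. The Type I bound is also used throughout, to work at the single scale $\sqrt\tau$. We do not settle backward uniqueness for general Type I solutions when $n\ge5$, or at Type II singularities.

\end{document}
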